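# Multiplicities and automatic continuity for complex spherical spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a reductive spherical subgroup of a connected complex reductive group $G$, and regard both as real Lie groups. We prove that every invariant linear form on a Harish-Chandra module extends continuously to the smooth globalization. When $X=G/H$ is tempered, we determine the invariant forms on every standard module, with no genericity assumption. They form the dual of the coordinate ring of a fibre of the map from Langlands parameters of $X$ to Langlands parameters of $G$. The derived fibre computes the higher homology. The proofs use no classification of spherical subgroups.

## 1. Introduction

Let $G$ be a connected complex reductive group, $H$ a reductive algebraic subgroup, possibly disconnected, and $X=G/H$. Throughout, $X$ is *spherical*: a Borel subgroup has an open orbit on it. Equivalently, the holomorphic functions on $X$ form a multiplicity free module. Akhiezer [Ak] characterized this property, for all Stein manifolds with a connected compact group action, by the existence of an antiholomorphic involution preserving the orbits.

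Holomorphic functions see only the holomorphic representations of $G$. The basic problem of harmonic analysis on $X$ is to determine

$$\dim \operatorname{Hom}_G(\pi,C^\infty(X))=\dim\operatorname{Hom}_H(\pi,\mathbb C)$$

for smooth, generally infinite-dimensional representations $\pi$ of the real group $G$. These numbers can exceed one, so an involution cannot account for them.

### Previous results

- The multiplicities of irreducible representations are uniformly bounded (Kobayashi–Oshima [KO]).
- They are at most one for the Gan–Gross–Prasad pairs (Aizenbud–Gourevitch [AG], Sun–Zhu [SZ]). The same holds for complex symmetric pairs, by the recent proofs of van Dijk's conjecture (Li–Xiao–Yu [LXY], Ge [Ge]).
- Kuit and Sayag [KS] determined the invariant forms on the principal series in the most continuous part of $L^2(X)$, for *generic* parameters. Sakellaridis [Sa] had obtained a generic formula for unramified $p$-adic representations.
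- The relative Langlands program [SV, BZSV] predicts that multiplicities are governed by a dual group of $X$. For Galois pairs, Prasad [Pr] proposed to relate them to the degree of a finite map of parameter spaces. For $p$-adic $(GL_{n+1},GL_n)$, Chan [Ch] proved multiplicity one and Ext-vanishing for all standard modules.
- Automatic continuity for spherical subgroups is a conjecture going back to Casselman; see [AGKL] and [BK, Problem 11.3]. It is known for symmetric subgroups [BD, BrD], for subgroups containing a maximal unipotent subgroup (see [AGKL]), and in some rank one branching problems [FO].

### Results

Fix a maximal compact subgroup $K\subset G$ such that $K_H=K\cap H$ is maximal compact in $H$. Write $\mathfrak g_{\mathbb R},\mathfrak h_{\mathbb R}$ for the underlying real Lie algebras. Write $V^\infty$ for the Casselman–Wallach globalization of a Harish-Chandra module $V$. Linear forms on $V^\infty$ are always continuous.

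**Theorem A.** *For every reductive spherical subgroup $H$ and every Harish-Chandra $(\mathfrak g_{\mathbb R},K)$-module $V$, restriction is an isomorphism*
$$\operatorname{Hom}_H(V^\infty,\mathbb C)\xrightarrow{\ \sim\ }\operatorname{Hom}_{\mathfrak h_{\mathbb R},K_H}(V,\mathbb C).$$

Let $B=TN$ be a Borel subgroup, with $T\cap K$ a maximal torus of $K$. Let $W$ be the Weyl group, $\rho$ the half sum of the positive roots, and $E_\chi$ the irreducible rational $G$-module of highest weight $\chi$. Write

$$\mathbb C[X]=\bigoplus_{\chi\in\Lambda^+}E_\chi,\qquad \Lambda=\mathbb Z\Lambda^+,\qquad \mathfrak a=\mathbb C\Lambda\subset\mathfrak t^*,\qquad r=\dim\mathfrak a .$$

Let $W_X\subset W$ be the little Weyl group of $X$.

We call $X$ *tempered* if no root is orthogonal to $\Lambda$. For semisimple $G$ this is equivalent to temperedness of $L^2(X)$, by [BeKo] and (K2) below. Examples are the symmetric spaces attached to quasi-split real forms, and all $X$ with $r=\dim T$.

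Define
$$\Phi_G=\{(\lambda,\mu)\in\mathfrak t^*\times\mathfrak t^*:\lambda-\mu\in X^*(T)\}/W,$$
$$\Phi_X=\{(\lambda,\mu)\in\mathfrak a\times\mathfrak a:\lambda-\mu\in\Lambda\}/W_X .$$

Both are disjoint unions of affine spaces, because point stabilizers in reflection groups are reflection groups. Inclusion induces a finite morphism
$$\iota:\Phi_X\longrightarrow\Phi_G .$$

The points of $\Phi_G$ are the Langlands parameters $\mathbb C^\times\to\check G$. If $X$ has no spherical roots of type N in the sense of [SV], the points of $\Phi_X$ are the Langlands parameters with values in the dual group $\check G_X$, and $\iota$ is induced by $\check G_X\to\check G$ [SV, KnS].

For $\varphi\in\Phi_G$, let $I(\varphi)$ be the standard module whose unique irreducible quotient has parameter $\varphi$.

**Theorem B.** *Suppose that $X$ is tempered. For every $\varphi\in\Phi_G$,*
$$\operatorname{Hom}_H(I(\varphi)^\infty,\mathbb C)\ \cong\ \mathbb C[\iota^{-1}(\varphi)]^*,$$
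*where $\iota^{-1}(\varphi)$ is the scheme-theoretic fibre. Moreover, for all $i\ge0$,*
$$H_i(\mathfrak h_{\mathbb R},K_H;I(\varphi))\ \cong\ \operatorname{Tor}_i^{\mathcal O_{\Phi_G}}(\iota_*\mathcal O_{\Phi_X},\mathbb C_\varphi).\tag{1}$$

The parameter may be singular, $I(\varphi)$ may be reducible, and the fibre may be non-reduced.

**Corollary C.** *Suppose that $X$ is tempered.*

1. *If $\pi$ is irreducible with parameter $\varphi$, then $\dim\operatorname{Hom}_H(\pi,\mathbb C)$ is at most the length of $\iota^{-1}(\varphi)$. Equality holds for every irreducible principal series, and so for every irreducible tempered representation.*
2. *Suppose that $r=\dim T$. Then the standard module with parameter $[\lambda,\mu]$ has no higher homology, and its space of invariant forms has dimension*
$$\#\{w\in W: w(\lambda-\mu)\in\Lambda\}\,/\,|W_X| .$$
3. *The following are equivalent: all irreducible representations have multiplicity at most one; all irreducible tempered representations do; $\iota$ is a closed immersion.*

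For example, every standard module of $GL_{2n+1}(\mathbb C)$ has exactly $\binom{2n+1}{n}$ independent $Sp_{2n}(\mathbb C)$-invariant forms.

We do not obtain a multiplicity formula for non-tempered $X$, and (1) is false there. If $H=G$ is semisimple and nontrivial, the standard module with parameter $[\rho,-\rho]$ has nonzero $(\mathfrak g_{\mathbb R},K)$-homology, although $\Lambda=0$.

### Method

The standard modules with a given lowest $K$-type form a family that quantizes a line bundle on a Grothendieck–Springer space (§3). For tempered $X$, the equations $\xi|_{\mathfrak h}=0$ cut out a complete intersection in that space. It follows that the coinvariants of the family are free over the invariant differential operators (§4). A free module is determined in codimension one, and we identify it there using the products $f\overline{f'}$ of holomorphic functions on $X$ (§5). The same products supply enough Eisenstein integrals to prove Theorem A (§6).

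## 2. Preliminaries

Fix a $W$-invariant inner product on $X^*(T)\otimes\mathbb R$ and extend it bilinearly to $\mathfrak t^*$. Write $E(\nu)$ for a weight space. Put $U=U(\mathfrak g)$, $S=\mathbb C[\mathfrak g^*]$ and $x_0=eH$.

### 2.1. Knop's theorems

Let $L\supset T$ be the Levi subgroup whose roots are those orthogonal to $\Lambda$. It is standard, since $\Lambda^+$ consists of dominant weights. Let $L_0\subset L$ be the common kernel of the characters in $\Lambda$. Thus $X$ is tempered exactly when $L=T$.

Let $Z$ be the algebra of $G$-invariant algebraic differential operators on $X$. Evaluation at $x_0$ gives $Z=U^H/(\mathfrak hU)^H$, and $\operatorname{gr}Z=\mathbb C[\mathfrak h^\perp]^H$. We use the following results [Kn1, §§6–8; Kn2, §§3–4; Kn3]; see also [Ti].

**(K1)** The group $W_X$ preserves $\Lambda$ and $\rho+\mathfrak a$, and acts on $\mathfrak a$ as a reflection group. There is an isomorphism $Z\cong\mathbb C[\rho+\mathfrak a]^{W_X}$, $D\mapsto p_D$, such that $D$ acts on $E_\chi\subset\mathbb C[X]$ by $p_D(\chi+\rho)$. The map $\mathfrak h^\perp/\!/H\to\mathfrak g^*/\!/G$ can be identified with $\mathfrak a/W_X\to\mathfrak t^*/W$. In particular, $Z$ is finite over the centre of $U$.

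**(K2)** The map $\mathfrak h^\perp\to\mathfrak h^\perp/\!/H$ is flat. Its general fibre is a single $H$-orbit, with stabilizer conjugate in $G$ to $L_0$.

We also use that $H$ has finitely many orbits on $G/B$.

**Lemma 1.** *If $X$ is tempered, then $\dim X=r+\dim G/B$ and $\rho\in\mathfrak a$.*

*Proof.* By (K2), $\dim X=r+\dim H-(\dim T-r)$. Adding $\dim X=\dim G-\dim H$ gives the first claim.

Let $x$ lie in the open $B$-orbit. The characters of $B$ trivial on $B_x$ are those in $\Lambda$, so $B_x$ maps onto $L_0\subset B/N$. The two groups have the same dimension, so the unipotent kernel is trivial. Thus $B_x$ is abelian and acts on $T_xX=\mathfrak b/\mathfrak b_x$ with determinant $2\rho$. But $T_xX$ is an orthogonal representation of the reductive group $G_x$. Hence $4\rho\in\Lambda$. ∎

### 2.2. Representations of complex groups

For $\nu=\lambda-\mu\in X^*(T)$, let $I(\lambda,\mu)$ be the Harish-Chandra module obtained by normalized induction from the character $t^\lambda\bar t^{\mu}$ of $B$. A $K$-type $E$ occurs in it with multiplicity $\dim E(\nu)$. Let $J(\lambda,\mu)$ be the irreducible subquotient containing the *lowest $K$-type*, the one of extremal weight $\nu$. We use the Zhelobenko–Langlands classification [Du]:

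- Every irreducible Harish-Chandra module is some $J(\lambda,\mu)$, and two of these are isomorphic exactly when the pairs are $W$-conjugate.
- If $\operatorname{Re}(\lambda+\mu)$ is dominant, then $I(\lambda,\mu)$ has a unique maximal proper submodule, with quotient $J(\lambda,\mu)$. This is the standard module $I([\lambda,\mu])$. It is generated by its lowest $K$-type.
- If $\operatorname{Re}(\lambda+\mu)=0$, then $I(\lambda,\mu)$ is irreducible. These are the irreducible tempered modules.
- For dominant $\chi,\chi'$, we have $E_\chi\otimes\overline{E_{\chi'}}=J(\chi+\rho,\chi'+\rho)$.

### 2.3. Holomorphic derivatives

We have $\mathfrak g_{\mathbb R}\otimes\mathbb C=\mathfrak g^{1,0}\rtimes\mathfrak k_{\mathbb C}$, with $\mathfrak g^{1,0}\cong\mathfrak g$. A locally finite $K$-action extends uniquely to a rational $G$-action. So a $(\mathfrak g_{\mathbb R},K)$-module is the same as a $U$-module $V$ with a rational $G$-action for which $U\otimes V\to V$ is equivariant. Here $U$ acts by holomorphic derivatives. For a finite-dimensional $K$-module $E$,
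$$\operatorname{Hom}_{\mathfrak g_{\mathbb R},K}(U\otimes E,V)=\operatorname{Hom}_K(E,V).$$

Abbreviate $H_i(V)=H_i(\mathfrak h_{\mathbb R},K_H;V)$. By the analogous decomposition of $\mathfrak h_{\mathbb R}\otimes\mathbb C$, this is the homology of the Chevalley–Eilenberg complex
$$(\wedge^\bullet\mathfrak h\otimes V)^H,\tag{2}$$
where $\mathfrak h$ acts through $U$ and $H$ acts through the rational action. In particular,
$$H_0(V)=(V/\mathfrak hV)^H,\qquad H_0(V)^*=\operatorname{Hom}_{\mathfrak h_{\mathbb R},K_H}(V,\mathbb C).$$

The algebra $Z=U^H/(\mathfrak hU)^H$ acts on $H_0(V)$, functorially in $V$. If $j:V\to C^\infty(X)$ is a morphism and $\ell(v)=j(v)(x_0)$, then $\ell\circ D$ is the form attached to $D\circ j$.

Likewise, the algebra $Z'$ of antiholomorphic invariant operators acts on $H_0(V)$, and commutes with $Z$. Conjugating coefficients in (K1), we identify $Z'$ with $\mathbb C[\rho+\mathfrak a]^{W_X}$, so that it acts on $\overline{E_{\chi'}}$ by evaluation at $\chi'+\rho$.

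### 2.4. A flatness lemma

**Lemma 2.** *Let $Y\to\operatorname{Spec}R$ be a flat morphism of separated schemes of finite type over $\mathbb C$. Let $\mathcal L$ be a line bundle with $H^{>0}(Y,\mathcal L)=0$. Then $H^0(Y,\mathcal L)$ is flat over $R$, and its fibre at a point $z$ is $H^0(Y_z,\mathcal L)$.*

*Proof.* A Čech complex is a finite right resolution of $H^0(Y,\mathcal L)$ by flat modules. Hence that module is flat, and the resolution stays exact after base change. ∎

## 3. Standard modules in families

This section does not involve $H$. The vanishing and generation statements in Lemma 3 go back to Broer [Br], and Proposition 4 is a form of Zhelobenko's theory of minimal $K$-types. We give proofs because we need the precise filtered statements.

Fix a dominant $\nu\in X^*(T)$, with stabilizer $W_\nu$, and put $R=\mathbb C[\mathfrak t^*]^{W_\nu}$. The map $\lambda\mapsto[\lambda,\lambda-\nu]$ identifies $\operatorname{Spec}R$ with a component $\Phi_G^\nu$ of $\Phi_G$. Every component arises in this way.

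Call $E_\kappa$ *lower* if $\kappa<\nu$ in the dominance order. For an equivariant $U$-module or $S$-module $V$, let $qV$ be its quotient by the submodule generated by all lower isotypic components. The functor $q$ is right exact.

Let $P\supset B^-$ be the parabolic subgroup whose nilradical $\mathfrak u$ has the roots $\alpha$ with $(\alpha,\nu)<0$. Let $L_\nu\supset T$ be its Levi subgroup. The line bundle $\mathcal L=G\times_P\mathbb C_\nu$ on $G/P$ has space of sections $E_\nu$. We also write $\mathcal L$ for its pullbacks. Put
$$\widetilde{\mathfrak g}=G\times_P\mathfrak u^\perp\subset G/P\times\mathfrak g^*,\qquad \Gamma=H^0(\widetilde{\mathfrak g},\mathcal L).$$

The variety $\widetilde{\mathfrak g}$ is smooth of dimension $\dim G$ and proper over $\mathfrak g^*$. So $\Gamma$ is a finitely generated graded $S$-module. The maps $\mathfrak u^\perp\to\mathfrak l_\nu^*\to\mathfrak l_\nu^*/\!/L_\nu$ define a flat morphism $\widetilde{\mathfrak g}\to\operatorname{Spec}R$ with general fibre $G/T$.

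**Lemma 3.**

(a) *We have $H^{>0}(\widetilde{\mathfrak g},\mathcal L)=0$ and $\Gamma=q(S\otimes E_\nu)$.*

(b) *The $R$-module $\operatorname{Hom}_G(E,\Gamma)$ is graded free of rank $\dim E(\nu)$. For $E=E_\nu$, it is generated by the inclusion of $E_\nu$ in degree zero.*

*Proof.* First, no lower type occurs in $H^\bullet(\widetilde{\mathfrak g},\mathcal L)$. Indeed,
$$\operatorname{Hom}_G(E_\kappa,H^n(\widetilde{\mathfrak g},\mathcal L))=H^n\big(P,\ \operatorname{Sym}(\mathfrak g/\mathfrak u)\otimes\mathbb C_\nu\otimes E_\kappa^*\big)$$
is a subquotient of the $L_\nu$-invariants in
$$\wedge^n\mathfrak u^*\otimes\operatorname{Sym}(\mathfrak g/\mathfrak u)\otimes\mathbb C_\nu\otimes E_\kappa^* .$$
If $\kappa<\nu$, every weight of this space has inner product with $\nu$ at least
$$(\nu-\kappa,\nu)=|\nu-\kappa|^2+(\nu-\kappa,\kappa)>0 .$$
So there are no invariants.

Put $\mathcal N=G\times_P\mathfrak u$. Push forward the Koszul resolution of $\widetilde{\mathfrak g}$ in $G/P\times\mathfrak g^*$. By the Kempf–Lascoux–Weyman theorem [We, Theorem 5.1.2 and §5.4], the groups $H^n(\widetilde{\mathfrak g},\mathcal L)$ are the cohomology of a minimal equivariant complex of graded free modules
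$$F^n=\bigoplus_{j-i=n}S(-i)\otimes H^j(G/P,\wedge^i\mathcal N\otimes\mathcal L).$$
The terms with $i=0$ contribute only $S\otimes E_\nu\subset F^0$.

We claim that the terms with $i>0$ are generated by lower types. By Bott's theorem on $G/B^-$, a type $E_\kappa$ in $H^j(G/P,\wedge^i\mathcal N\otimes\mathcal L)$ satisfies
$$\kappa=w\nu+\big(w(\rho-\beta)-\rho\big),$$
where $w\in W$ and $\beta$ is a sum of $i$ distinct roots $\alpha$ with $(\alpha,\nu)>0$. We have $w\nu\le\nu$. Also $w(\rho-\beta)\le\rho$, because $w(\rho-\beta)$ has the form $\frac12\sum_{\alpha>0}\pm\alpha$. So $\kappa\le\nu$. Equality would force $w\nu=\nu$ and $w(\rho-\beta)=\rho$, hence $(\beta,\nu)=0$. This is impossible for $i>0$, which proves the claim.

Suppose that the last nonzero $F^n$ had $n>0$. By minimality, $H^n$ would contain a lower type, a contradiction. This gives the vanishing, and an exact sequence $F^{-1}\to F^0\to\Gamma\to0$. Applying $q$ gives $\Gamma=q\Gamma=q(S\otimes E_\nu)$.

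For (b), the module is graded and finitely generated. By Lemma 2 it is flat, hence free, and its general fibre is $\operatorname{Hom}_T(E,\mathbb C_\nu)$. For $E=E_\nu$ it has rank one, so it is generated in its lowest degree. ∎

Define the $(\mathfrak g_{\mathbb R},K)$-module
$$\Delta_\nu=q(U\otimes E_\nu),$$
with the filtration induced by the usual filtration of $U$. If $V$ has no lower types, then $\operatorname{Hom}(\Delta_\nu,V)=\operatorname{Hom}_K(E_\nu,V)$.

**Proposition 4.** *We have $\operatorname{gr}\Delta_\nu=\Gamma$ and $\operatorname{End}(\Delta_\nu)=R$. The module $\Delta_\nu$ is free over $R$, and*
$$\Delta_\nu\otimes_R\mathbb C_\varphi\cong I(\varphi)\qquad\text{for all }\varphi\in\Phi_G^\nu .$$

*Proof.* Take the compact picture of $I(\lambda,\lambda-\nu)$, with $\lambda$ an indeterminate. This is a $(\mathfrak g_{\mathbb R},K)$-module
$$\mathcal I=\mathbb C[\mathfrak t^*]\otimes H^0(G/T,\mathcal L)$$
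with no lower types.

An element $x\in\mathfrak g\subset U$ acts on $\mathcal I$ as multiplication by the function $(gT,\lambda)\mapsto\langle g\lambda,x\rangle$, plus an operator independent of $\lambda$. To see this at $k\in K$, decompose $\operatorname{Ad}(k^{-1})x$ along $\mathfrak n\oplus\mathfrak t\oplus\mathfrak n^-$. The first component acts by zero and the second through $\lambda+\rho$. The third is congruent modulo $\mathfrak n^{0,1}$ to an element of $\mathfrak k_{\mathbb C}$, so it acts independently of $\lambda$.

Filter $\mathcal I$ by degree in $\lambda$. Then $\operatorname{gr}\mathcal I=H^0(G/T\times\mathfrak t^*,\mathcal L)$ as an $S$-module. Pullback along the dominant map $G/T\times\mathfrak t^*\to\widetilde{\mathfrak g}$, $(gT,\lambda)\mapsto[g,\lambda]$, embeds $\Gamma$ in $\operatorname{gr}\mathcal I$.

The inclusion of $E_\nu$ in degree zero extends to a filtered map $\Delta_\nu\to\mathcal I$. The composite
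$$\Gamma=q(S\otimes E_\nu)\twoheadrightarrow\operatorname{gr}\Delta_\nu\to\operatorname{gr}\mathcal I$$
is the embedding just described. Therefore $\operatorname{gr}\Delta_\nu=\Gamma$, and $\Delta_\nu$ embeds in $\mathcal I$ with the induced filtration.

Now
$$\operatorname{End}(\Delta_\nu)=\operatorname{Hom}_K(E_\nu,\Delta_\nu)\subset\operatorname{Hom}_K(E_\nu,\mathcal I)=\mathbb C[\mathfrak t^*].$$
An endomorphism is multiplication by the corresponding polynomial $a$, since the two agree on $E_\nu$. By Lemma 3(b), $\operatorname{gr}\operatorname{End}(\Delta_\nu)=R$.

Specializing $\lambda$ maps $\Delta_\nu$ onto the submodule of $I(\lambda,\lambda-\nu)$ generated by $E_\nu$. This submodule has $J(\lambda,\lambda-\nu)$ as a quotient. So $a$ acts on the line $\operatorname{Hom}(\Delta_\nu,J(\lambda,\lambda-\nu))$ by $a(\lambda)$. By §2.2, $a$ is $W_\nu$-invariant. Thus $\operatorname{End}(\Delta_\nu)\subset R$, and equality follows from the equality of associated graded algebras.

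Lemma 3(b) now shows that $\operatorname{Hom}_K(E,\Delta_\nu)$ is $R$-free of rank $\dim E(\nu)$.

Finally, $I(\varphi)$ is generated by $E_\nu$ and has no lower types, so $\Delta_\nu$ maps onto it. The algebra $R$ acts on the line $\operatorname{Hom}(\Delta_\nu,I(\varphi))$ by evaluation at $\varphi$, as one sees in the irreducible quotient. So $\Delta_\nu\otimes_R\mathbb C_\varphi$ maps onto $I(\varphi)$. Both have the same finite $K$-multiplicities, so the map is an isomorphism. ∎

## 4. A complete intersection

In §§4–5, $X$ is tempered. Keep $\nu$ fixed, and put
$$M_\nu=H_0(\Delta_\nu),\qquad d=|W\nu\cap\Lambda| .$$

**Proposition 5.** *We have $H_i(\Delta_\nu)=0$ for $i>0$, and $M_\nu$ is a free $Z$-module of rank $d$.*

*Proof.* Let $Y=\widetilde{\mathfrak g}\times_{\mathfrak g^*}\mathfrak h^\perp$, as a scheme.

*Step 1: the fibres of $Y\to\mathfrak h^\perp/\!/H$ have dimension at most $\dim G/B$.* Consider
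$$Y'=\{(gB^-,\xi)\in G/B^-\times\mathfrak h^\perp:\ \xi\perp\operatorname{Ad}(g)\mathfrak n^-\}.$$
It maps onto $Y$, because every linear form on $\mathfrak l_\nu$ vanishes on the nilradical of some Borel subalgebra. The map $Y'\to\mathfrak t^*$, $(gB^-,\xi)\mapsto(g^{-1}\xi)|_{\mathfrak t}$, lifts the map to $\mathfrak g^*/\!/G=\mathfrak t^*/W$. So it suffices to bound its fibres.

Fix the image in $\mathfrak t^*$ and the point $gB^-$. Then $\xi$ is prescribed on $\mathfrak h+\operatorname{Ad}(g)\mathfrak b^-$. The set of such $\xi$ is either empty or an affine space of dimension equal to the codimension of the $H$-orbit of $gB^-$. There are finitely many $H$-orbits, so the bound follows.

*Step 2: flatness and vanishing.* By Step 1 and Lemma 1,
$$\dim Y\le r+\dim G/B=\dim X=\dim\widetilde{\mathfrak g}-\dim H .$$
But $Y$ is cut out of the smooth variety $\widetilde{\mathfrak g}$ by $\dim H$ equations. So it is a complete intersection of pure dimension $\dim X$, and is Cohen–Macaulay. The base $\mathfrak h^\perp/\!/H$ is smooth of dimension $r$. The fibre bound therefore implies that $Y$ is flat over it.

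The Koszul complex $\wedge^\bullet\mathfrak h\otimes\mathcal L$ on $\widetilde{\mathfrak g}$ resolves $\mathcal L|_Y$. Its terms have no higher cohomology, by Lemma 3. Hence
$$H^n(Y,\mathcal L)=H_{-n}(\wedge^\bullet\mathfrak h\otimes\Gamma)\qquad(n\in\mathbb Z).$$
The left side vanishes for $n<0$, and the right side vanishes for $n>0$. So both vanish for $n\ne0$, and $H^0(Y,\mathcal L)=\Gamma/\mathfrak h\Gamma$.

By Lemma 2, the direct summand $(\Gamma/\mathfrak h\Gamma)^H$ is flat over $\mathbb C[\mathfrak h^\perp]^H$. It is a graded quotient of the finitely generated module $(\mathbb C[\mathfrak h^\perp]\otimes E_\nu)^H$. Hence it is graded free.

*Step 3: the rank.* A general fibre of $\mathfrak h^\perp\to\mathfrak h^\perp/\!/H$ is a reduced orbit $H\xi$. Since $\mathfrak a$ contains regular elements, (K1) gives $\xi=g\lambda$ with $\lambda\in\mathfrak t^*$ regular. The subgroups $g^{-1}H_\xi g$ and $L_0$ of $T$ are $G$-conjugate, hence $W$-conjugate. Changing $g$, we may assume that they are equal.

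The fibre of $\widetilde{\mathfrak g}$ over $\xi$ is reduced and consists of the points $gwP$ with $w\in W/W_\nu$. At $gwP$, the group $H_\xi\cong L_0$ acts on $\mathcal L$ by $w\nu$. By Lemma 2, the rank is
$$\dim\Big(\bigoplus_{\eta\in W\nu}\mathbb C_\eta\Big)^{L_0}=d .$$

*Step 4: quantization.* Filter the complex (2) for $V=\Delta_\nu$, giving $\mathfrak h$ degree one. The filtration is exhaustive and bounded below. The associated graded complex is the Koszul complex $(\wedge^\bullet\mathfrak h\otimes\Gamma)^H$, which has homology only in degree zero. Thus $H_{>0}(\Delta_\nu)=0$, and $\operatorname{gr}M_\nu=(\Gamma/\mathfrak h\Gamma)^H$ as a $\operatorname{gr}Z$-module. A homogeneous basis lifts to a $Z$-basis of $M_\nu$. ∎

## 5. The space of parameters

Put $\mathfrak c=\mathfrak a/W_X$. Since $\rho\in\mathfrak a$, both $Z$ and $Z'$ are identified with $\mathbb C[\mathfrak c]$. Put
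$$\Phi=\iota^{-1}(\Phi_G^\nu)=\{(\lambda,\mu)\in\mathfrak a\times\mathfrak a:\lambda-\mu\in W\nu\cap\Lambda\}/W_X .$$
Projection to $\lambda$ and to $\mu$ gives finite maps $p_1,p_2:\Phi\to\mathfrak c$, each of degree $d$.

**Lemma 6.** *There is a closed subset $\Sigma\subset\mathfrak c$ of codimension at least two such that $(p_1,p_2)$ is a closed immersion over $(\mathfrak c\smallsetminus\Sigma)\times\mathfrak c$.*

*Proof.* The map is finite. So it suffices to show that it is injective and unramified when $\lambda$ avoids finitely many affine subspaces of codimension at least two.

A point with the same image as $[\lambda,\mu]$ has the form $[\lambda,y\mu]$, with $y\in W_X$. Put $\eta=\lambda-\mu$ and $\eta'=\lambda-y\mu$. Both lie in $W\nu$, and
$$(1-y)(\lambda-\eta)=\eta'-\eta .$$
There are finitely many triples $(y,\eta,\eta')$. If $1-y$ has rank at least two, this equation confines $\lambda$ to codimension at least two.

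Otherwise $y=1$, or $y$ is the reflection in some vector $\alpha$. In the latter case, $(\eta,\eta)=(\eta',\eta')$ gives $(\lambda,\alpha)(\mu,\alpha)=0$. So $y$ fixes $\lambda$ or $\mu$, and in either case $[\lambda,y\mu]=[\lambda,\mu]$. This proves injectivity.

Let $A$ and $A'$ be the stabilizers of $\lambda$ and $\mu$ in $W_X$. The stabilizer of the pair is $A\cap A'$. So $p_1$ is étale at $[\lambda,\mu]$ if $A\subset A'$, and $p_2$ is étale there if $A'\subset A$.

Both groups are generated by reflections. If neither inclusion holds, there are reflections $s\in A\smallsetminus A'$ and $s'\in A'\smallsetminus A$. They are distinct, so the equations $s\lambda=\lambda$ and $s'(\lambda-\eta)=\lambda-\eta$ confine $\lambda$ to codimension two. ∎

The commuting actions of $R$, $Z$ and $Z'$ make $M_\nu$ a coherent sheaf on $\Phi_G^\nu\times\mathfrak c\times\mathfrak c$. Let $\Theta=(\iota,p_1,p_2)$ be the finite map from $\Phi$ to this space.

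**Proposition 7.** *There is an isomorphism $M_\nu\cong\mathbb C[\Phi]$ of $R\otimes Z\otimes Z'$-modules.*

*Proof.* If $d=0$, both sides vanish. Assume $d>0$.

*Step 1: the support of $M_\nu$ contains $\Theta(\Phi)$.* Let $\chi,\chi'\in\Lambda^+$ with $\chi-\chi'\in W\nu$. The map $f\otimes\overline{f'}\mapsto f\overline{f'}$ embeds the irreducible module
$$E_\chi\otimes\overline{E_{\chi'}}=J(\chi+\rho,\chi'+\rho)$$
in $C^\infty(X)$. By Proposition 4, this module is a quotient of $\Delta_\nu$. Evaluation at $x_0$ therefore gives a nonzero linear form on $M_\nu$. By Proposition 4 and §2.3, it is an eigenvector for $R\otimes Z\otimes Z'$ with eigenvalue $\Theta([\chi+\rho,\chi'+\rho])$.

Every $\eta\in W\nu\cap\Lambda$ is such a difference $\chi-\chi'$. We may add any element of $\Lambda^+$ to both $\chi$ and $\chi'$, and $\Lambda^+$ is Zariski dense in $\mathfrak a$. So the points $[\chi+\rho,\chi'+\rho]$ are Zariski dense in $\Phi$. The support is closed, which proves Step 1.

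*Step 2: $M_\nu$ is a sheaf on the reduced variety $\Theta(\Phi)$.* By Proposition 5, the fibre of the $Z$-module $M_\nu$ at $c\in\mathfrak c$ has dimension $d$. For general $c$, its support contains the $d$ distinct points of $\Theta(p_1^{-1}(c))$. So the fibre is the direct sum of the one-dimensional modules at these points.

A function vanishing on $\Theta(\Phi)$ therefore acts by zero on general fibres. Since $M_\nu$ is free over $Z$, it acts by zero on $M_\nu$.

*Step 3: identification.* By Lemma 6, over $\mathfrak c\smallsetminus\Sigma$ we may regard $M_\nu$ as a coherent sheaf on the smooth scheme $p_1^{-1}(\mathfrak c\smallsetminus\Sigma)$. By Step 2 it has generic rank one on each component. It is torsion free, because it is free over $Z$ and $p_1$ is finite.

After enlarging $\Sigma$ by a set of codimension at least two, this sheaf is a line bundle. The components of $\Phi$ are affine spaces, so the line bundle is trivial. Since $M_\nu$ is free over $Z$ and $\Phi$ is smooth, sections extend across codimension two on both sides:
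$$M_\nu=H^0(\mathfrak c\smallsetminus\Sigma,M_\nu)\cong H^0\big(p_1^{-1}(\mathfrak c\smallsetminus\Sigma),\mathcal O\big)=\mathbb C[\Phi].\qquad∎$$

**Proof of (1).** Let $\varphi\in\Phi_G^\nu$, and let $C_\bullet$ be a finite free resolution of $\mathbb C_\varphi$ over $R$. By Proposition 4, $\Delta_\nu\otimes_RC_\bullet$ resolves $I(\varphi)$. By Proposition 5, its terms have no higher homology. Therefore
$$H_i(I(\varphi))=H_i(M_\nu\otimes_RC_\bullet)\cong\operatorname{Tor}_i^R(\mathbb C[\Phi],\mathbb C_\varphi).\qquad∎$$

The first assertion of Theorem B follows from the case $i=0$ and Theorem A.

## 6. Proof of Theorem A

We no longer assume that $X$ is tempered. This section is independent of §§3–5.

Fix a norm $\|\cdot\|$ on $G$. Let $\mathcal A_n$ be the space of $F\in C^\infty(X)$ such that
$$\sup_{g\in G}\|g\|^{-n}\,|(uF)(gx_0)|<\infty\qquad\text{for all }u\in U(\mathfrak g_{\mathbb R}).$$
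It is a smooth Fréchet representation of moderate growth. By the Casselman–Wallach theorem [BK], every morphism from a Harish-Chandra module $V$ to $\mathcal A_n$ extends to a continuous $G$-map on $V^\infty$.

### 6.1. Taylor series

Fix a finite-dimensional $K$-module $E$, and put
$$M_E=H_0(U\otimes E)=(U/\mathfrak hU\otimes E)^H .$$
Its associated graded module is $(\mathbb C[\mathfrak h^\perp]\otimes E)^H$. By (K2), $M_E$ is a free $Z$-module of rank $m=\dim E^{L_0}$.

A $K$-map $j:E\to C^\infty(X)$ defines a linear form $\tau(j)$ on $M_E$ by
$$\tau(j)(u\otimes e)=(u\,j(e))(x_0).$$
We have $\tau(Dj)=\tau(j)\circ D$ for $D\in Z$.

**Lemma 8.** *If $j$ is $Z$-finite, then $j(E)$ consists of real analytic functions. If also $\tau(j)=0$, then $j=0$.*

*Proof.* Let $x_a$ be an orthonormal basis of $\mathfrak k$ for an invariant inner product. Let $y_a\in\mathfrak g_{\mathbb R}$ be the image of $x_a$ under the complex structure. The functions in $j(E)$ are finite under the commuting operators $\Omega_K=\sum x_a^2$ and $\Omega=\sum(x_a-iy_a)^2$, since the latter lies in the centre of $U$.

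The symbol of $2\Omega_K-\Omega$ has definite real part $\sum(x_a^2+y_a^2)$. So this operator is elliptic, and the functions are analytic. If $\tau(j)=0$, the whole $(\mathfrak g_{\mathbb R},K)$-module generated by $j(E)$ vanishes at $x_0$. The Taylor series at $x_0$ are then zero, and $X$ is connected. ∎

### 6.2. Eisenstein integrals

By a *meromorphic eigenfamily* we mean a meromorphic family of $K$-maps $j(\lambda):E\to C^\infty(X)$, for $\lambda\in\mathfrak a$, with two properties:

- $Dj(\lambda)=p_D(\lambda+\rho)j(\lambda)$ for all $D\in Z$.
- Near each point of $\mathfrak a$ there are $n$ and a holomorphic function $a\not\equiv0$ such that $aj$ is holomorphic with values in $\operatorname{Hom}_K(E,\mathcal A_n)$.

**Lemma 9.** *There are meromorphic eigenfamilies $j_1,\dots,j_m$ that are holomorphic and linearly independent at some point of $\mathfrak a$.*

*Proof.* We use complex powers, as in [BrD, KS]. Let $X^\circ$ be the open $B$-orbit. For $\chi\in\Lambda$, let $f_\chi$ be the rational $B$-eigenfunction of weight $\chi$ that equals $1$ at a fixed point of $X^\circ$.

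The ideal of $X\smallsetminus X^\circ$ contains a $B$-eigenfunction. So $\mathfrak a$ has a basis $\chi_1,\dots,\chi_r\in\Lambda^+$ such that each $f_{\chi_i}$ vanishes outside $X^\circ$. For $\lambda=\sum\lambda_i\chi_i$ and $\eta\in\Lambda$, put
$$\Psi_{\lambda,\eta}=\overline{f_{-\eta}}\ \prod_i|f_{\chi_i}|^{2\lambda_i}$$
on $X^\circ$, and extend it by zero. It has any prescribed number of continuous derivatives once all $\operatorname{Re}\lambda_i$ are large. Under $B$ it transforms by the character $t^\lambda\bar t^{\lambda-\eta}$.

Locally on $X^\circ$, it is a branch of $\prod f_{\chi_i}^{\lambda_i}$ times an antiholomorphic function. Hence $\Psi_{\lambda,\eta}^{-1}D\Psi_{\lambda,\eta}$ is polynomial in $\lambda$. By (K1) it equals $p_D(\lambda+\rho)$ when all $\lambda_i$ are nonnegative integers, and therefore always.

For $e^*\in E^*(-\eta)$, define a $K$-map by
$$j_{\eta,e^*}(\lambda)(e)=\int_K\langle e^*,k^{-1}e\rangle\ k\cdot\Psi_{\lambda,\eta}\ dk .$$

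*Continuation and growth.* The function $v_e(k)=\langle e^*,k^{-1}e\rangle$ is a vector in the compact picture of the principal series $\pi_\lambda=I(\lambda+\rho,\lambda-\eta+\rho)^\infty$. Invariance of integration of densities on $G/B$ gives
$$j_{\eta,e^*}(\lambda)(e)(gx_0)=\int_K\big(\pi_\lambda(g^{-1})v_e\big)(k)\ \Psi_{\lambda,\eta}(k^{-1}x_0)\,dk .\tag{3}$$

After a shift of the $\lambda_i$, the last factor is a real analytic function on $K$ times a product of complex powers of nonnegative real analytic functions. None of these vanishes identically, because $K$ is Zariski dense in $G$. By the theorem of Atiyah and Bernstein–Gelfand [At], this factor continues meromorphically to all $\lambda$ as a distribution on $K$. After its poles are cleared, its order is locally bounded in $\lambda$.

For $u\in U(\mathfrak g_{\mathbb R})$, the $C^s(K)$-norm of $\pi_\lambda(g^{-1})\pi_\lambda(u)v_e$ is $O(\|g\|^n)$, locally uniformly in $\lambda$. The exponent $n$ depends on $s$ but not on $u$. So (3) defines a meromorphic eigenfamily.

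*Independence.* Take $\lambda=\chi=\sum\lambda_i\chi_i$ with all $\lambda_i$ large integers. Let $\eta$ run over the finitely many weights of $E$ that lie in $\Lambda$. Then $\chi-\eta\in\Lambda^+$, and
$$\Psi_{\chi,\eta}=f_\chi\overline{f_{\chi-\eta}}$$
is a $B$-eigenvector in the irreducible module $V_\eta=E_\chi\otimes\overline{E_{\chi-\eta}}\subset C^\infty(X)$.

Since $G=KB$, this vector is $K$-cyclic. By Schur orthogonality, the maps $j_{\eta,e^*}(\chi)$ span
$$\operatorname{Hom}_K(E,V_\eta)\cong\operatorname{Hom}_G(E\otimes E_{\chi-\eta},E_\chi).$$
By the tensor product formula of Parthasarathy, Ranga Rao and Varadarajan [PRV], this space has the same dimension as
$$\{e\in E(\eta):\ x_\alpha^{\langle\chi-\eta,\alpha^\vee\rangle+1}e=0\text{ for all simple }\alpha\},$$
where $x_\alpha$ is a root vector.

If $\alpha$ is a root of $L$, the condition says $x_\alpha e=0$. Otherwise it is vacuous, because the $\lambda_i$ are large. So this is the space on which $L$ acts by the character $\eta$. Summing over $\eta$ gives $\dim E^{L_0}=m$.

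The $V_\eta$ are pairwise non-isomorphic, so their sum in $C^\infty(X)$ is direct. Hence $m$ of the maps $j_{\eta,e^*}(\chi)$ are linearly independent. ∎

### 6.3. Removing the poles

**Proposition 10.** *Every $Z$-finite linear form on $M_E$ equals $\tau(j)$ for some $n$ and some $Z$-finite $K$-map $j:E\to\mathcal A_n$.*

*Proof.* Choose a $Z$-basis $b_1,\dots,b_m$ of $M_E$. Define polynomial families of linear forms by
$$\varepsilon_i(\lambda)\Big(\sum_kD_kb_k\Big)=p_{D_i}(\lambda+\rho).$$
For the families of Lemma 9,
$$\tau(j_k(\lambda))=\sum_ic_{ki}(\lambda)\,\varepsilon_i(\lambda),$$
where $c_{ki}(\lambda)=\tau(j_k(\lambda))(b_i)$ is meromorphic. By Lemmas 8 and 9, $\det(c_{ki})\not\equiv0$. Inverting the matrix gives meromorphic eigenfamilies $\Xi_i$ with
$$\tau(\Xi_i(\lambda))=\varepsilon_i(\lambda).$$

We claim that $\Xi_i$ is everywhere holomorphic, with values locally in some $\operatorname{Hom}_K(E,\mathcal A_n)$. At a given point, choose a nonzero holomorphic germ $a$ that makes $a\Xi_i$ holomorphic in this sense, with as few prime factors as possible.

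Suppose that $a$ has a prime factor $a_1$. On the hypersurface $a_1=0$, the value of $a\Xi_i$ is a $Z$-eigenvector, and $\tau(a\Xi_i)=a\varepsilon_i=0$. By Lemma 8, $a\Xi_i$ vanishes on that hypersurface. By Weierstrass division, which holds for Fréchet-valued functions by the Cauchy integral formula, $(a/a_1)\Xi_i$ is holomorphic. This contradicts the choice of $a$. So $a$ is a unit, and the claim follows.

A $Z$-finite form factors through $M_E/\mathfrak JM_E=(Z/\mathfrak J)^m$ for an ideal $\mathfrak J$ of finite codimension. Averaging over $W_X$ shows that $Z/\mathfrak J$ embeds in the finite-dimensional algebra $\mathbb C[\rho+\mathfrak a]/\mathfrak J\,\mathbb C[\rho+\mathfrak a]$. So the form is a finite linear combination of partial derivatives of the $\varepsilon_i$ at points of $\mathfrak a$. The same combination of derivatives of the $\Xi_i$ is the required $j$. ∎

### 6.4. End of the proof

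Restriction is injective because $V$ is dense in $V^\infty$.

Let $\ell\in H_0(V)^*$, and choose a surjection $U\otimes E\to V$. Then $H_0(V)$ is a quotient of $M_E$. It is killed by an ideal of finite codimension in the centre of $U$. By (K1), it is finite-dimensional.

Proposition 10 gives a $Z$-finite map $j:E\to\mathcal A_n$ such that $\tau(j)$ is the pullback of $\ell$. Extend $j$ to a morphism $U\otimes E\to\mathcal A_n$. It sends the kernel of $U\otimes E\to V$ to a $(\mathfrak g_{\mathbb R},K)$-module of analytic functions, all vanishing at $x_0$. Such a module is zero.

We obtain a morphism $V\to\mathcal A_n$, which extends to $V^\infty$. Evaluation at $x_0$ is then a continuous $H$-invariant extension of $\ell$. This proves Theorem A and completes the proof of Theorem B. ∎

## 7. Consequences

**Proof of Corollary C.**

1. The representation $\pi$ is a quotient of $I(\varphi)^\infty$, which gives the bound. An irreducible principal series has the same $K$-multiplicities as its standard module, so the two are isomorphic.

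2. Here $\iota$ is a finite map between smooth schemes of the same pure dimension, so it is flat. The higher Tor groups vanish. Over $\Phi_G^\nu$, the degree of $\iota$ is
$$\sum_{\eta\in(W\nu\cap\Lambda)/W_X}[W_\eta:W_\eta\cap W_X]=\frac{|W_\nu|\,|W\nu\cap\Lambda|}{|W_X|},$$
which is the stated number.

3. If $\iota$ is a closed immersion, part 1 gives multiplicity at most one. Conversely, suppose that all irreducible tempered representations have multiplicity at most one. Scale $\lambda+\mu$ while fixing $\lambda-\mu$. This makes $\mathbb C[\iota^{-1}(\Phi_G^\nu)]$ a finite graded algebra over $\mathbb C[\Phi_G^\nu]$. The vertex $[\nu/2,-\nu/2]$ is a tempered parameter, so its fibre has length at most one. By the graded Nakayama lemma, the algebra is generated by $1$ as a module. Thus $\iota$ is a closed immersion. ∎

Explicitly, $\iota$ is a closed immersion exactly when, for every $\eta\in\Lambda$, we have $W\eta\cap\Lambda=W_X\eta$ and the restriction map
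$$\mathbb C[\mathfrak t^*]^{W_\eta}\to\mathbb C[\mathfrak a]^{W_\eta\cap W_X}$$
is onto.

**Examples.** We insert the known weight lattices and little Weyl groups; see [KnS, Ti]. In the first four rows, $\Lambda=X^*(T)$. In the last two, the standard module is induced from characters $\omega_i$ of $\mathbb C^\times$.

| $X$ | $W_X$ | Multiplicity of a standard module |
|---|---|---|
| $(GL_{n+1}\times GL_n)/GL_n$ | $W$ | $1$ |
| $(SO_{n+1}\times SO_n)/SO_n$ | $W$ | $1$ |
| $GL_{2n+1}/Sp_{2n}$ | $S_{n+1}\times S_n$ | $\binom{2n+1}{n}$ |
| $SO_{2n+1}/GL_n$ | $W(B_{\lceil n/2\rceil})\times W(B_{\lfloor n/2\rfloor})$ | $\binom{n}{\lfloor n/2\rfloor}$ |
| $GL_n/O_n$ | $S_n$ | $1$ if all $\omega_i(-1)=1$, otherwise $0$ |
| $GL_{2n}/(GL_n\times GL_n)$ | $W(C_n)$ | $1$ if the $\omega_i$ split into pairs $\{\omega,\omega^{-1}\}$, otherwise $0$ |

The first two rows recover the multiplicity one theorems of [AG, SZ] for these complex pairs.

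**Characters of $H$.** The theorems also cover forms that transform by a continuous character $\psi$ of $H$. Embed $H/[H,H]$ in a torus $T'$, and extend $\psi$ to a continuous character $\psi'$ of $T'$. The graph $H'\subset G\times T'$ of the map $H\to T'$ is reductive and spherical, and $(G\times T')/H'$ is tempered if $X$ is. Theorems A and B then apply to
$$\operatorname{Hom}_{H'}(\pi\boxtimes\psi'^{-1},\mathbb C)=\operatorname{Hom}_H(\pi,\psi).$$
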